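\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\U}{\mathcal U}
\newcommand{\Q}{\mathbb Q}
\newcommand{\W}{\mathcal W}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}:}

\title{Linear orders from NIP formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an unstable NIP formula, in an arbitrary theory, gives rise to a definable linear quasi-order with infinitely many classes. Hence a theory interprets an infinite linear order if and only if one of its NIP formulas is unstable. This strengthens a theorem of Simon, which assumes that the whole theory is NIP and yields only a $\bigvee$-definable order.
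\end{abstract}

\section{Introduction}

A formula $\varphi(x;y)$ is \emph{NIP} if its instances form a family of finite VC-dimension. It is \emph{unstable} if there are $a_i,b_j$, $i,j<\omega$, such that $\varphi(a_i;b_j)$ holds exactly when $i<j$. An infinite linear order has both properties, and so does the incidence relation between points and half-planes. One may ask whether every formula with both properties conceals a linear order.

Shelah \cite{Sh} showed that such a formula yields a definable partial order with infinite chains. The question whether every unstable NIP theory interprets an infinite \emph{linear} order is attributed in \cite{Si} to Shelah and Hrushovski; it is also recorded in \cite{SS} and \cite[Conjecture 4.10]{Rz}. The closest earlier result is due to Simon \cite[Theorem 5.12]{Si}: an unstable NIP theory has a $\bigvee$-definable linear quasi-order with infinite chains. In the $\omega$-categorical case this order is definable.

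We answer the question positively, and under a weaker hypothesis. If one formula $\varphi(x;y)$ is NIP and unstable, then the sort of $y$ carries a linear quasi-order with infinitely many classes which is definable from $\varphi$ with parameters: see Theorem \ref{th:main}. Other formulas, including those obtained from $\varphi$ by quantification, may have the independence property. Since a linear order is itself NIP, this characterizes the theories which interpret an infinite linear order. It also applies to any class of finite graphs of bounded VC-dimension.

Simon moreover obtains $\mu$ independent $\bigvee$-definable orders on a type of op-dimension at least $\mu$ \cite[Theorem 5.8]{Si}. We construct one order and do not prove a definable version of that statement.

\smallskip
Think of the instances of $\varphi$ as sets of points. In Sections \ref{sec:mono} and \ref{sec:sys} we find finitely many regions such that sufficiently different sets are comparable under inclusion on most regions. The direction of the inclusion may depend on the region, as it does when half-planes are compared on different vertical strips. In Section \ref{sec:lin} we pass to a family of types for which the directions agree, the analogue of a family of parallel half-planes. A majority vote and a counting argument then give the order.

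The idea of starting from a maximal family of mutually indiscernible sequences is taken from \cite[Lemma 5.5]{Si}. The centres of Section \ref{sec:mono} are the average types of stability theory. Lemma \ref{lem:comb} is a variant of Neumann's lemma, and Lemma \ref{lem:front} borrows the density arguments of forcing.

\section{Preliminaries}

We work in a monster model $\U$ of a complete theory, with imaginaries. Definable sets may have parameters. For background, see \cite{Guide}.

\medskip\noindent
\underline{\textbf{Assumption}}: $\varphi(x;y)$ is an unstable NIP formula, without parameters.

\medskip
Values of $y$ are called \emph{points}, and we identify $a$ with the set of points $\varphi(a;\U)$. The same convention will be used for other NIP formulas, such as Boolean combinations of instances of $\varphi$. Along an indiscernible sequence of such sets, membership of a point changes a bounded number of times.

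Let $Y$ be a definable set of points. The \emph{trace} of $a$ on $Y$ is $a\cap Y$, which we identify with its code. We write $a\le_Y b$ and $a<_Y b$ for inclusion and strict inclusion of traces. If neither $a<_Yb$ nor $b<_Ya$, then $a$ and $b$ are \emph{unordered} on $Y$: their traces are equal or incomparable.

\begin{fact}\label{fact}
\begin{enumerate}
\item \cite[Lemma 6.7.9]{Ho} For each $n$ there is $h$ with the following property. Label the inner nodes of a full binary tree of height $h$ by points, and its leaves by sets, so that a leaf contains a point on its branch exactly when the branch turns right there. Then there are labels $y_1,\dots,y_n$ and $a_1,\dots,a_n$ with $y_i\in a_j\iff i\le j$.
\item \cite{Er} Given $k,n$ and $\varepsilon>0$, if $M$ is large enough then every subset of $\{1,\dots,M\}^k$ of density at least $\varepsilon$ contains a product of $k$ sets of size $n$.
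\item (Neumann, see \cite[Section 4.2]{Ho}) If no coordinate of a tuple is algebraic over $A$, then some conjugate over $A$ differs from it in every coordinate.
\item (Sauer--Shelah) A family of finite VC-dimension has polynomially many traces on a set of $n$ points.
\end{enumerate}
\end{fact}

\subsection{Frames}

A \emph{frame} over $A$ is a tuple $I=(I_1,\dots,I_k)$, $k\ge1$, of sequences indexed by $\Q$ and mutually indiscernible over $A$. An \emph{index} $c\in\Q^k$ picks one term from each sequence; we write $c$ also for the tuple of those terms. A tuple $b$ is \emph{generic} if $I$ is a frame over $Ab$. A complete type over $AI$ is generic if its realizations are. A \emph{generic sequence} is a sequence $(x_j:j\in\Q)$ whose addition to $I$ gives a frame over $A$. A sequence is \emph{in} a type $r$ if all its terms realize $r$.

Ramsey's theorem, compactness and an automorphism over $A$ give the following two operations.

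$\bullet$ Any small tuple can be \emph{made generic}, retaining every formula over $A$ that it satisfies with all increasing tuples from $I$. In particular, subtuples which were already generic keep their types over $AI$.

$\bullet$ From an infinite sequence, or from finite sequences of unbounded length, one can \emph{extract} a generic sequence, retaining every formula over $A$ that holds of all increasing tuples from the sequence and from $I$.

Restricting each sequence of $I$ to an open interval gives a \emph{subframe}. It is the image of $I$ under an automorphism over $A$ which sends each generic type to its restriction. Statements about realizations of a generic type therefore pass to subframes.

\begin{lemma}\label{lem:comb}
Let $r$ be a generic type and $\theta(x,x';c)$ a formula over $A$, symmetric in $x,x'$. Join two realizations of $r$ if they satisfy $\theta$ for every index $c$. Let $f_1,\dots,f_g$, $g\geq 1$, be $A$-definable functions of $(x,c)$. Call a sequence $f_l$-injective if $f_l(\cdot,c)$ is injective on it for every $c$.

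Suppose that for each $l$, some vertex has an infinite $f_l$-injective sequence of neighbours. Then there is a generic sequence in $r$ which is $f_l$-injective for all $l$, and whose terms are pairwise at distance at most $4g$.
\end{lemma}
\begin{proof}
By extraction and conjugation, every vertex $x$ is a term of an $f_l$-injective generic sequence $S_l(x)$ of diameter at most $2$. We take these sequences conjugate as $x$ varies. Along them, each of the functions is either injective or constant.

Start with a constant sequence. Suppose that $(x_n:n<\omega)$ has diameter at most $4(l-1)$ and is injective for $f_1,\dots,f_{l-1}$. Make the union of the $S_l(x_n)$ generic and fix $c$. Choose $x'_n\in S_l(x_n)$ successively, so that it takes a new value under each function which is injective on $S_l(x_n)$. The remaining functions agree on $x_n$ and $x'_n$. Thus $(x'_n)$ is injective for $f_1,\dots,f_l$ at $c$, and by genericity at every index. Its diameter is at most $4l$. At the end, extract; the bound on distances persists by compactness.
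\end{proof}

\subsection{Generic sequences}

Our frame will come with a definable family of sets of points $Y_c$, called \emph{cells}. If $W$ is definable over $A$, a statement made \emph{on $W$} is meant to hold on $W\cap Y_c$ for every $c$. For generic tuples it suffices to check one $c$.

A generic sequence $(x_j)$ \emph{rises} on $W$ if some point of $W\cap Y_c$ lies in $x_j$ exactly for $j>0$. It \emph{falls} if some such point lies in $x_j$ exactly for $j\le0$, and it \emph{flips} if it rises or falls. It has a \emph{spike} if some such point distinguishes $x_0$ from all the other terms. Bounded alternation and indiscernibility give the following.

$\bullet$ A generic sequence which is not weakly increasing on $W$ falls or has a spike. So does a non-constant one which does not rise.

$\bullet$ A non-constant generic sequence which does not flip is an antichain, with a spike at each term. We call it a \emph{sunflower}. There is $n$, depending only on the formula, such that each point of $W\cap Y_c$ lies in at most $n$ terms or in all but at most $n$ terms. The majority of any $2n+1$ terms therefore agrees, at each such point, with almost all terms.

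\subsection{Definable classes of types}

A \emph{class} on a definable set $X$ is a closed set $\Sigma$ of global types concentrating on $X$ with the following property: for each $\psi(x;z)$, the set of $b$ such that $\psi(x;b)$ \emph{meets} $\Sigma$ (belongs to one of its types) is definable, over a fixed finite set of parameters. The space of all types on $X$ is a class, and so is the intersection of a class with a formula.

We use for types the same notation as for elements. Thus $y\in p$ means that the formula ``$y\in x$'' belongs to $p$, and this defines the traces of $p$. Similarly $p\le_Yu$ means that the formula $x\le_Yu$ belongs to $p$.

Let $f:X\to P$ be definable and let $\sqsubseteq$ be a definable quasi-order on $P$. Write $p\lhd q$ if there are $\pi\sqsubset\pi'$ in $P$ such that $p$ contains $f(x)\sqsubseteq\pi$ and $q$ contains $\pi'\sqsubseteq f(x)$.

\begin{lemma}\label{lem:front}
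Every class $\Sigma$ has a subclass $\Sigma^*$, defined uniformly from $\Sigma$, $f$ and $\sqsubseteq$, such that:
\begin{enumerate}
\item there are no $p,q\in\Sigma^*$ with $p\lhd q$;
\item if $p\lhd q$ in $\Sigma$, then $p\lhd q^*$ for some $q^*\in\Sigma^*$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U_\pi$ be the formula $\pi\sqsubseteq f(x)$, and let $\Pi$ be the set of $\pi$ for which $U_\pi$ meets $\Sigma$. Call $\psi(x)$ \emph{null} if every $\pi\in\Pi$ lies below some $\pi'\in\Pi$ such that $\psi\wedge U_{\pi'}$ misses $\Sigma$. Null formulas form an ideal, which contains all formulas missing $\Sigma$, and being null is a definable condition. Let $\Sigma^*$ consist of the types containing no null formula. A formula meets $\Sigma^*$ exactly when it is not null, so $\Sigma^*$ is a subclass. For $\pi\in\Pi$ the formula $U_\pi$ is not null, which gives (2).

For (1), let $\pi_1\sqsubset\pi_2$ with $\pi_2\in\Pi$, and let $\psi$ be $f(x)\sqsubseteq\pi_1$. Take $\pi\in\Pi$. Either $\psi\wedge U_\pi$ is inconsistent, or $\pi\sqsubseteq\pi_1\sqsubseteq\pi_2$. As $\psi\wedge U_{\pi_2}$ is inconsistent, $\psi$ is null.
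\end{proof}

\section{Monotone sequences}\label{sec:mono}

Call a frame over $\emptyset$ \emph{admissible} if $I_1$ is constant and each $I_l$, $l\ge2$, is a sequence of pairs $(a_{l,j},a'_{l,j})$ with $\bigcap_j(a_{l,j}\triangle a'_{l,j})=\emptyset$. Its cells are
\[Y_c=\bigcap_{2\le l\le k}\bigl(a_{l,c_l}\triangle a'_{l,c_l}\bigr).\]
For $k=1$, each cell is the set of all points. If the cells are non-empty, then by mutual indiscernibility the $k-1$ sets in this intersection are independent. So NIP bounds $k$.

Fix an admissible frame $I$, with $k$ maximal, for which some generic sequence rises on the cells. One exists because $\varphi$ is unstable. From now on $A$ denotes a set over which $I$ is a frame. A \emph{difference} is a set of the form $a\setminus a'$.

\begin{lemma}\label{lem:max}
There is no sequence of differences $b_l=a_l\setminus a'_l$, $l\ge1$, for which one of the following holds for all $n$. There are a sequence $(x_j)$, generic over $\{a_l,a'_l:l\le n\}$, and points $y_1,\dots,y_n$ in a cell, such that:
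\begin{enumerate}
\item[(a)] each $y_i$ distinguishes two terms of $(x_j)$, and $y_i\in b_l\iff l<i$ for $l\le n$; or
\item[(b)] each $y_i$ witnesses that $(x_j)$ flips, and distinguishes $b_i$ from every $b_l$, $l<i$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Ramsey and compactness we may assume that $(x_j)$ and $((a_l,a'_l):l\in\Q)$ together with $I$ form a frame. In case (a), we get a point in a cell which distinguishes two of the $x_j$ and lies in $b_l$ exactly for $l<0$. Then one of $(a_l)$, $(a'_l)$ takes different values at this point on the two sides of $0$. In case (b), we get a point at which $(x_j)$ flips and one of $(a_l)$, $(a'_l)$ is non-constant.

In both cases we have two new sequences and a point at which one flips and the other is non-constant. From the non-constant one, form a sequence of consecutive pairs, one of which is distinguished by the point. By bounded alternation, no point distinguishes all the pairs. Adding this sequence to $I$ gives an admissible frame. The flipping sequence, reversed if necessary, is generic for that frame and rises on its cells. This contradicts the maximality of $k$.
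\end{proof}

\begin{defi}
A \emph{configuration} $(A,r,W,\W)$ consists of a generic type $r$ over $AI$, a finite family $\W$ of $A$-definable sets of points, and a member $W\in\W$. A generic sequence in $r$ is \emph{free} if it is non-constant on every member of $\W$. We require that some free sequence rises on $W$. An \emph{extension} of a configuration is a configuration obtained by enlarging $A$ and $r$.

The configuration is \emph{tame} if every free sequence is strictly monotone on $W$, and no realization of $r$ is incomparable on $W$ with all terms of a free sequence.
\end{defi}

\begin{lemma}\label{lem:mono}
Suppose that a generic sequence in $r_0$ rises on $W^0$. There is a configuration $(A,r,W,\W)$ with $r\supseteq r_0$ in which every free sequence that flips on $W$ is monotone on $W$. Moreover, all members of $\W$ lie in $W^0$, and each $Z\in\W\setminus\{W\}$ is disjoint from some difference over $A$ which contains $W$.
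\end{lemma}
\begin{proof}
Suppose not. We build configurations with distinguished set $W^l$ and family $\{W^l,Z_1,\dots,Z_l\}$, all satisfying the last clause. The sets $Z_i$ may shrink along the way.

At stage $l\ge1$, the previous configuration has a free sequence $(x_j)$ which rises on $W^{l-1}$ and is not increasing there. Put $b_l=x_1\setminus x_{-1}$, add $x_{\pm1}$ to the base, and keep the terms indexed by $(-1,1)$. A point witnessing a rise lies in $b_l$, whereas a point witnessing a fall or a spike does not. Hence the sequence rises on $W^l:=W^{l-1}\cap b_l$ and is non-constant on $Z_l:=W^{l-1}\setminus b_l$.

For $i<l$, colour the pair $(i,l)$ red if the sequence rises on $Z_i$. Otherwise colour it blue. In the blue case the sequence is non-constant on $Z_i\setminus b_l$, and we replace $Z_i$ by this set. The new type is that of $x_0$.

We have $Z_i\subseteq b_l$ for $l<i$, and $Z_i\cap b_i=\emptyset$. By Ramsey's theorem there is an infinite set of stages which is all blue or all red. These two cases contradict (a) and (b) of Lemma \ref{lem:max} respectively.
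\end{proof}

\begin{lemma}\label{lem:tame}
Let $(A,r,W,\W)$ be given by Lemma \ref{lem:mono}. Either it has a tame extension, or there is a tame configuration with family $\{W\}$ for some Boolean combination of instances of $\varphi$ in place of $\varphi$.
\end{lemma}
\begin{proof}
Comparisons are made on $W$. Call a tuple $(x_1,\dots,x_n)$ \emph{bad} if its terms are pairwise incomparable and, for each $i<n$, some point lies in $x_j$ exactly for $j>i$. By extraction, there is a bound $n_0$ on the length of generic bad tuples in $r$ which are injective on every member of $\W$.

\step1 Centres. A \emph{centre of order $0$} is a realization of $r$. A \emph{centre of order $n+1$} is the majority of suitably many terms of a generic sunflower of centres of order $n$; for $n=0$ we require the sunflower to be free. Centres of order $n$ are instances of a fixed Boolean combination $\varphi_n$. Each comes with a tree of sunflowers whose leaves realize $r$.

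Given a generic tuple of centres of positive order, make their trees generic and fix a cell. By descending in the trees, we can replace the centres one at a time by leaves, without changing their values at finitely many given points. Since the last sunflowers are free, we can keep the leaves distinct on each member of $\W$. Hence no generic bad tuple of centres of positive order is longer than $n_0$.

\step2 The orders of centres are bounded. Otherwise, take a centre $t_0$ of very large order, make its tree generic and fix a cell. Given $t_{l-1}$, choose two terms $s_l,t_l$ of its sunflower, with respective spike points $y'_l,y_l$, such that:

$\bullet$ $s_l$ and $t_l$ agree with $t_{l-1}$ at all points chosen earlier;

$\bullet$ none of $t_{l-1},s_1,\dots,s_{l-1}$ distinguishes $y_l$ from $y'_l$.

\noindent
This is possible by the pigeonhole principle. Every later $s_i$ agrees with $t_l$ at $y_l$ and $y'_l$. The set $t_l$ contains exactly one of these two points, and $s_l$ contains exactly the other. So the $s_l$ are pairwise incomparable.

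By Ramsey's theorem, pass to a subsequence on which the value of $s_i$ at $y_l$ is the same for all $i<l$. One of $y_l,y'_l$ then has this value at $s_i$ for $i\le l$, and the opposite value for $i>l$. Up to reversal, we have a long bad tuple, contradicting Step 1.

\step3 For centres of positive order, use the family $\{W\}$. Let $n$ be maximal such that some free sequence $(x_j)$ of centres of order $n$ rises. It is strictly increasing, by Lemma \ref{lem:mono} if $n=0$ and by Step 1 otherwise. Add $x_{\pm1}$ to the base and let $r'$ be the type of $x_0$ over the new base and $I$.

A free sunflower in $r'$ would give a centre of order $n+1$ between $x_{-1}$ and $x_1$. By conjugation there would be one between any two terms of $(x_j)$. From these we could extract a rising sequence, contrary to the choice of $n$. So every free sequence in $r'$ flips, and is therefore strictly monotone.

Suppose that this configuration has no tame extension. Then some $w_1\models r'$ is incomparable with all terms of a free sequence, which we may take generic over $w_1$. Add $w_1$ to the base and pass to the type of those terms. This type says that $x$ is incomparable with $w_1$ and differs from it on every member of the family. Repeating, we get an infinite antichain $w_1,w_2,\dots$, from which we extract a free antichain in $r'$. This is a contradiction.
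\end{proof}

\begin{lemma}\label{lem:one}
In a tame configuration there is $Z\in\W$ such that:
\begin{itemize}
\item[$(\dagger)$] no realization of $r$ is unordered on $W$ with all terms of an infinite sequence in $r$ which is injective on $Z$.
\end{itemize}
In particular, every generic sequence in $r$ which is non-constant on $Z$ is strictly monotone on $W$.
\end{lemma}
\begin{proof}
Otherwise apply Lemma \ref{lem:comb} to the relation of being unordered on $W$ and to the traces on the members of $\W$. We get a free sequence $(x_j)$ and a path from $x_0$ to $x_1$. Make all of this generic. By tameness we may assume that the sequence is strictly increasing on $W$.

By tameness and extraction, each vertex $w$ of the path is unordered with only finitely many $x_j$. So there is $\ell(w)\in[-\infty,\infty]$ such that $x_j<w$ for $j<\ell(w)$, and $w<x_j$ for $j>\ell(w)$. Adjacent vertices have the same $\ell$. But $\ell(x_0)=0$ and $\ell(x_1)=1$.
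\end{proof}

\section{Systems}\label{sec:sys}

\begin{defi}
A \emph{system} with \emph{error} $t>0$ consists of a definable family of sets of points, indexed by a definable set $X$ and of VC-dimension at most $d\ge1$, definable sets of points $Y_1,\dots,Y_m$, definable functions $e_1,\dots,e_m$ on $X$, and an integer $N$, such that:
\begin{itemize}
\item[$\bullet_0$] some infinite sequence in $X$ is strictly increasing on every $Y_i$ and injective under every $e_i$;
\item[$\bullet_1$] for all $w,u_1,\dots,u_N\in X$, there are fewer than $t$ indices $i$ such that the $e_i(u_j)$ are distinct and $w$ is unordered on $Y_i$ with every $u_j$;
\item[$\bullet_2$] either each $e_i(x)$ is the trace of $x$ on $Y_i$ (the system is \emph{plain}), or all $e_i$ are equal to one function $e$ (the system is \emph{marked}).
\end{itemize}
\end{defi}

\begin{prop}\label{prop:sys}
There is a system with $m\ge1000\,dt$.
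\end{prop}
\begin{proof}
\underline{Step 1}: Apply Lemmas \ref{lem:mono}, \ref{lem:tame} and \ref{lem:one}, starting with the set of all points. We obtain a tame configuration and a set $Z$ satisfying $(\dagger)$. If $Z\ne W$, then the formula is still $\varphi$. If in addition some generic sequence in $r$ flips on $Z$, start again from $r$, with $W^0=Z$.

This process stops. Otherwise, round $l$ produces $r_l,W_l,Z_l$ and a difference $b_l$ which contains $W_l$ and is disjoint from $Z_l$. All later sets lie in $Z_l$. A free sequence of round $n$ is non-constant on each $Z_l$, $l\le n$, so it flips on each $W_l$. This contradicts Lemma \ref{lem:max}(b).

Thus either $Z=W$, or no generic sequence in $r$ flips on $Z$. If $Z=W$, go to Step 3.

\step2 Assume that no generic sequence in $r$ flips on $Z$. We replace the traces on $Z\cap Y_c$ by a function which does not depend on $c$.

\smallskip\noindent
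\underline{Claim}: There is $n$ with the following property. For every finite tuple $G$ of realizations of $r$, every $x\in G$ and every subframe, there are an index $c$ of the subframe and at most $n$ points of $Z\cap Y_c$ which distinguish $x$ from all members of $G$ having a different trace on $Z\cap Y_c$.

\emph{Proof}: Suppose that this fails for $n$. Then it fails at every index for some generic tuple. By conjugation, each $x\models r$ is the distinguished member of such a tuple $G(x)$. Starting from one element, close $n$ times under $G$, make the result generic and fix a cell.

Build a binary tree as follows. At a node we have an element $x$ and fewer than $n$ points, those on the branch so far. Some $x'\in G(x)$ agrees with $x$ at those points and differs from it at a further point of $Z\cap Y_c$. Label the node by this point, and continue with $x$ on one side and $x'$ on the other. The tree has height $n$. If this is possible for all $n$, then Fact \ref{fact}(1) and extraction give a generic sequence in $r$ which rises on $Z$. This proves the claim.

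\smallskip
Let $D$ be large, and for $1\le i\le D$ let $F_i$ be the subframe indexed by $(i,i+1)$. Fix $x\models r$. Let $E_i$ be the set of traces of $x$ on $Z\cap Y_c$, for $c$ in $F_i$, and put $E_S=\bigcup_{i\in S}E_i$.

Suppose that for every $i$, no element of $E_i$ is algebraic over $AI$ and the other $E_l$. By Fact \ref{fact}(3), for each $S\subseteq\{1,\dots,D\}$ there is $x_S\models r$ whose trace differs from that of $x$ at every index of $F_i$ if $i\in S$, and at none if $i\notin S$. Apply the claim to $x$ and the $x_S$ in each $F_i$. We get at most $nD$ points on which the $2^D$ sets $x_S$ have distinct traces. For large $D$ this contradicts Fact \ref{fact}(4).

So there are $i$, an element $e(x)\in E_i$ and a minimal set $S\not\ni i$ such that $e(x)$ is algebraic over $AIE_S$. Since some generic sequence in $r$ is injective on $Z$, the set $S$ is non-empty. Pick $l\in S$, and take
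\[A'=A\cup(I\setminus F_l)\cup E_{S\setminus\{l\}},\qquad r'=\operatorname{tp}(x/A'F_l).\]
Then $F_l$ is a frame over $A'x$, and $e$ is an $A'$-definable function. By minimality, $e(x)$ is not algebraic over $A'F_l$, so some generic sequence in $r'$ is injective under $e$. Any such sequence is injective on $Z$, because $e(x)$ is algebraic over $A'F_lE_l$.

Replace $A,I,r$ by $A',F_l,r'$. By extraction, $(\dagger)$ now holds with ``injective under $e$'' in place of ``injective on $Z$''.

\step3 Let $e_c$ be the trace on $W\cap Y_c$ if $Z=W$, and let $e_c=e$ otherwise. By compactness, $(\dagger)$ follows from a finite fragment. Thus there are $N$, a formula $\rho\in r$, and a finite box of indices containing the terms of $I$ used in $\rho$, with the following property: no $w,u_1,\dots,u_N$ satisfying $\rho$ are such that, at every index $c$ of the box, the $e_c(u_j)$ are distinct and unorderedness on $W\cap Y_c$ holds between $w$ and each $u_j$. The same is true for every box of the same shape, with the corresponding conjugate of $\rho$. All these conjugates lie in $r$.

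Let $d\ge1$ bound the VC-dimension of the formula and put $\varepsilon=1/(1000d)$. By Fact \ref{fact}(2), choose a finite box $\Omega$ in which every subset of density at least $\varepsilon$ contains a box of that shape. Let $X$ be the conjunction of the conjugates of $\rho$ coming from $\Omega$. The sets $W\cap Y_c$ and the functions $e_c$, for $c\in\Omega$, satisfy $\bullet_1$ with $t=\varepsilon|\Omega|$. A generic sequence in $r$ which is injective under the $e_c$ is strictly monotone on $W$, and this gives $\bullet_0$.
\end{proof}

\section{Constructing linear orders}\label{sec:lin}

Fix a system as in Proposition \ref{prop:sys}. We write $\le_i$ and $<_i$ for $\le_{Y_i}$ and $<_{Y_i}$. In any system, $\bullet_1$ and the pigeonhole principle give the following, with $C=2^mN$.

\begin{itemize}
\item[$(*)$] Let $(u_j)$ be a sequence in $X$ which is injective under $e_i$ for all $i\in B$, and let $p$ be a type on $X$. Then for all but $C$ values of $j$, there are fewer than $t$ indices $i\in B$ such that neither $p<_iu_j$ nor $u_j<_ip$.
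\end{itemize}
The excluded values of $j$ are called \emph{exceptional} for $p$.

In a marked system, a sequence of types is \emph{$e$-free} if no formula $e(x)=a$ belongs to two of its terms. Let $p_1,\dots,p_n$ be types on $X$, assumed $e$-free in the marked case. By realizing finite parts of them, we find \emph{approximants} $u_1,\dots,u_n\in X$ as follows. Whenever the trace of $p_j$ on $Y_i$ is not included in that of $p_l$, some point of $Y_i$ lies in $p_j$ and $u_j$ but in neither $p_l$ nor $u_l$. In the marked case, the $e(u_j)$ are distinct.

\begin{lemma}\label{lem:short}
After possibly changing the system, there are a class $\Sigma$ on $X$, a set $B\subseteq\{1,\dots,m\}$ with $|B|\ge100\,dt$, and a sequence $(u_j,(y_{i,j})_{i\in B})_{j\in\Q}$, indiscernible over the parameters of the system and of $\Sigma$, such that:
\begin{itemize}
\item[$\boxtimes_1$] for $i\in B$, the sequence $(u_j)$ is strictly increasing on $Y_i$ and injective under $e_i$; moreover $y_{i,j}\in Y_i$, and $y_{i,j}\in u_l\iff j<l$;
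\item[$\boxtimes_2$] some $p\in\Sigma$ contains $y_{i,j}$ exactly when $j<0$;
\item[$\boxtimes_3$] if the system is marked, no $p,q\in\Sigma$ containing the same formula $e(x)=a$ satisfy $p\le_iu<_iu'\le_iq$, for any $i$ and $u,u'\in X$.
\end{itemize}
\end{lemma}
\begin{proof}
For a plain system with $m\ge100\,dt$, take all types on $X$ and use $\bullet_0$. So assume that the system is marked. Let $(x_j:j\in\Q)$ be an indiscernible sequence as in $\bullet_0$. Call a class \emph{wide} if it is not covered by finitely many formulas $e(x)=a$. Start with the wide class defined by $\bigwedge_i x_0\le_ix\le_ix_1$.

For each $i$ in turn, consider the map $x\mapsto(e(x),x)$ and the quasi-order
\[(a,u)\sqsubseteq(a',u')\iff a=a'\wedge u\le_iu'.\]
If the pairs $p\lhd q$ in the current class involve only finitely many values of $e$, remove those values. Otherwise apply Lemma \ref{lem:front}. In both cases the class remains wide. We end with a wide class $\Sigma$ satisfying $\boxtimes_3$.

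Let $Q\subseteq\{1,\dots,m\}$ be maximal such that $\Sigma$ contains arbitrarily long $e$-free sequences with pairwise distinct traces on each $Y_i$, $i\in Q$. Since $\Sigma$ is wide, the empty set has this property.

\medskip\noindent
\underline{Case 1}: $|Q|\ge m/2$. Take such a sequence $(p_j)$ and approximants $(u_j)$. By Ramsey's theorem we may assume that on each $Y_i$, $i\in Q$, the $u_j$ are strictly monotone or form an antichain. By $\bullet_1$, they form an antichain for fewer than $t$ indices. After reversing if necessary, they increase on all $Y_i$, $i\in B$, where $|B|\ge(m/2-t)/2\ge100\,dt$.

By the choice of approximants, the traces of the $p_j$ on these sets also increase. There are then points $y_{i,j}$ which lie in $p_l$, and in $u_l$, exactly when $j<l$. Meeting $\Sigma$ is a definable condition, so Ramsey and compactness give $\boxtimes_1$ and $\boxtimes_2$.

\medskip\noindent
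\underline{Case 2}: $|Q|<m/2$. Take a very long sequence as in the definition of $Q$. Say that a term is \emph{isolated at $i$} if it has a neighbourhood in $\Sigma$ on which the trace on $Y_i$ is constant. If it is not, then each of its neighbourhoods has infinitely many such traces.

Terms which are not isolated at $i\notin Q$ can be moved, one at a time, so that their traces on $Y_i$ become distinct, while staying $e$-free and distinct on the sets indexed by $Q$. By maximality there are boundedly many such terms. By maximality again and Ramsey's theorem, $N$ of the remaining terms have the same traces on all $Y_i$, $i\notin Q$. The union of suitable neighbourhoods of these terms is a formula $V$ such that:
\begin{itemize}
\item[$\boxplus$] the types of $\Sigma\cap V$ all have the same traces on the $Y_i$, $i\notin Q$, and $\Sigma\cap V$ is not covered by fewer than $N$ formulas $e(x)=a$.
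\end{itemize}

The class $\Sigma$ was obtained by intersecting with formulas and applying Lemma \ref{lem:front}. So it remains a class when its parameters are changed. Keeping the system fixed, let $X'$ be the definable set of all parameters for $\Sigma$ and $V$ for which $\boxplus$ holds. Each member of $X'$ defines a subset of $\bigcup_{i\notin Q}Y_i$. On any finite set of points of this union, it agrees with $N$ members of $X$ having distinct values under $e$.

Hence the new family has VC-dimension at most $d$. By $\bullet_1$, any two of its members are incomparable on fewer than $t$ of the $Y_i$, $i\notin Q$. So it satisfies $\bullet_1$ as a plain system, with $N=2$ and error $2t$. By conjugation it has a member between $x_{2n}$ and $x_{2n+1}$ for each $n$, which gives $\bullet_0$. It has more than $m/2\ge100\,d\cdot2t$ sets $Y_i$, so we are reduced to the plain case.
\end{proof}

We next arrange that the different $Y_i$ order the types of $\Sigma$ in the same direction.

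\begin{lemma}\label{lem:level}
We can shrink $B$, $\Sigma$ and the interval indexing the sequence so that $|B|\ge100\,t$ and the following hold.
\begin{itemize}
\item[$\boxtimes_4$] Every $p\in\Sigma$ has a \emph{level} $\ell(p)$ in the closure of the indexing interval: for $i\in B$, we have $y_{i,j}\in p$ if $j<\ell(p)$, and $y_{i,j}\notin p$ if $j>\ell(p)$.
\item[$\boxtimes_5$] There is an open subinterval $J$, containing the level of some type, such that every order automorphism of $J$ is induced by an automorphism of $\U$ fixing the parameters of the system and of $\Sigma$.
\item[$\boxtimes_6$] There are no $p,q\in\Sigma$, $s,s'\in B$ and $u,u',v\in X$ such that
\[p\le_su<_su'\le_sq\quad\text{and}\quad q\le_{s'}v\le_{s'}p.\]
\end{itemize}
\end{lemma}
\begin{proof}
The \emph{profiles} of a type $p$ are the truth values of $y_{i,j}\in p$, viewed as functions of $j$, for $i\in B$. A real number is a \emph{break} of $p$ if some profile is non-constant on each of its neighbourhoods. Given several breaks, we can move their neighbourhoods independently by indiscernibility, and so obtain a shattered set with one point for each break. Hence a type has at most $d$ breaks. A \emph{descent} of a profile is a break with value $1$ just to its left and $0$ just to its right.

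Among the types of $\Sigma$ all of whose profiles have a descent, choose $p$ with the largest number of breaks. Such types exist by $\boxtimes_2$. Some break $\tau$ is a descent for at least $|B|/d$ profiles. Let $B'$ be the set of indices of all profiles with a descent at $\tau$. Choose a small rational interval $[j_-,j_+]$ around $\tau$. Intersect $\Sigma$ with a formula of $p$ which records the following values, all at indices outside $(j_-,j_+)$:

$\bullet$ the values at $j_\pm$ of the profiles in $B'$;

$\bullet$ two differing values of a profile near each break other than $\tau$;

$\bullet$ for each profile, $d+1$ values on either side of one of its descents.

\noindent
For every type in the new class, each profile has a descent, since there are at most $d$ breaks. By maximality, such a type has only one break in $[j_-,j_+]$. Replacing $B$ by $B'$, we get $\boxtimes_4$ and $\boxtimes_5$ with $J=(j_-,j_+)$.

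For each pair $s,s'\in B$ in turn, consider the map $x\mapsto(x,x)$ and the quasi-order
\[(u,v)\sqsubseteq(u',v')\iff u\le_su'\wedge v'\le_{s'}v.\]
If $p\lhd q$, then the points $y_{s,j}$ show that $\ell(p)\le\ell(q)$, and the points $y_{s',j}$ give the reverse inequality. If some such pair has its level in $J$, apply Lemma \ref{lem:front}; this preserves $\boxtimes_5$. Otherwise pick $j_1<j_2$ in $J$, intersect $\Sigma$ with $y_{s,j_1}\in x\wedge y_{s,j_2}\notin x$, and replace $J$ by $(j_1,j_2)$. Either way no pair $p\lhd q$ remains. This gives $\boxtimes_6$.
\end{proof}

Write $p\prec q$ if, for more than half of the $i\in B$, the trace of $q$ on $Y_i$ is not included in that of $p$.

Suppose that $\ell(p)<\ell(q)$. Choose $j<j'$ between the two levels, not exceptional for $p$ and $q$ respectively. The points $y_{i,j}$ determine the direction of the comparisons in $(*)$, so $p<_iu_j<_iu_{j'}<_iq$ for all but at most $2t$ indices $i\in B$. Together with $\boxtimes_3$ and $\boxtimes_4$, this gives:

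\begin{itemize}
\item[$\boxtimes_7$] If $\ell(p)<\ell(q)$, then $p\prec q$ and $q\not\prec p$. Moreover, $p$ and $q$ have different traces on each $Y_i$, $i\in B$, and in the marked case they share no formula $e(x)=a$.
\end{itemize}

We need a similar statement within a single level. Call a sequence of types \emph{separated} if its traces on each $Y_i$, $i\in B$, are pairwise distinct, and it is $e$-free in the marked case.

\begin{lemma}\label{lem:height}
There is a constant $K$ with the following property. Given an infinite separated sequence in $\Sigma$ and $M<\omega$, there is $h:\Sigma\to\mathbb N$ whose values at two terms of the sequence differ by more than $M$, and such that
\[h(p)+K\le h(q)\ \Longrightarrow\ p\prec q\ \text{ and }\ q\not\prec p.\]
\end{lemma}
\begin{proof}
Put $D=C+1$. Take a long subsequence $p_1,\dots,p_n$ with approximants $w_1,\dots,w_n$. By Ramsey's theorem, we may assume that on each $Y_i$, $i\in B$, the $w_j$ strictly increase, strictly decrease, or form an antichain. Let $B^+$ and $B^-$ be the sets of indices of the first two kinds. By $\bullet_1$, fewer than $t$ indices are of the third kind.

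For $i\in B^+$, the choice of approximants excludes $p_l\le_iw_j$ when $j<l$, and $w_j\le_ip_l$ when $j>l$. Among any $D$ consecutive values of $j$, one is not exceptional for $p_l$. Hence each of the inequalities
\[w_{l-D}<_ip_l,\qquad p_l<_iw_{l+D}\]
fails for fewer than $t$ indices $i\in B^+$. The same holds for the reversed inequalities on $B^-$. If both $B^+$ and $B^-$ had size at least $2t$, then $p_l$ and $p_{l+2D+1}$ would contradict $\boxtimes_6$. So, reversing if necessary, we may assume that $|B^+|\ge|B|-3t\ge0.97|B|$.

For $p\in\Sigma$, let $h(p)$ be the least $j$ such that $p\le_iw_j$ for at least $|B|/10$ indices $i\in B^+$, or $n+1$ if there is no such $j$. Then $l\le h(p_l)\le l+D$ whenever $l\le n-D$. This gives the first assertion, for $n$ large.

Write $h=h(p)$. If $j<h$ is not exceptional for $p$, then $w_j<_ip$ for more than $0.8|B|$ indices $i\in B^+$. The same therefore holds for $j=h-D$, if this is positive.

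Now let $h+2D+1\le j\le n$ and put $l=h+D+1$. If $w_j\le_ip$ held for at least $|B|/10$ indices of $B^+$, we could find $s,s'\in B^+$ with
\[p\le_sw_h<_sw_{l-D}<_sp_l,\qquad p_l<_{s'}w_{l+D}\le_{s'}w_j\le_{s'}p.\]
This contradicts $\boxtimes_6$. So if such a $j$ is not exceptional, then $p<_iw_j$ for more than $0.8|B|$ indices of $B^+$. The same therefore holds for $j=h+3D$, if this is at most $n$.

Take $K=4D$. If $h(p)+K\le h(q)$, then $p<_iw_{h(p)+3D}\le_iw_{h(q)-D}<_iq$ for more than $0.6|B|$ indices. The conclusion follows.
\end{proof}

By a \emph{linear quasi-order} we mean a transitive relation under which any two elements, equal or not, are comparable.

\begin{thm}\label{th:main}
Let $\varphi(x;y)$ be an unstable NIP formula in any complete theory. Then there is a linear quasi-order on the sort of $y$ which has infinitely many classes and is definable from $\varphi$ with parameters.
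\end{thm}
\begin{proof}
We may take the theory to be that of the bipartite graph defined by $\varphi$. Apply Proposition \ref{prop:sys} and Lemmas \ref{lem:short} and \ref{lem:level}.

\step1 A definable quasi-order. The \emph{coordinates} are the traces on the $Y_i$, $i\in B$, together with $e$ in the marked case. A formula $V$ meeting $\Sigma$ \emph{fixes} a trace if that trace is constant on $\Sigma\cap V$. It fixes $e$ if all types of $\Sigma\cap V$ contain one formula $e(x)=a$.

Among the formulas meeting $\Sigma$ whose levels lie in a compact subinterval of $J$, choose $V(x;v_0)$ fixing a maximal set of coordinates. Write $V_v$ for $\Sigma\cap V(x;v)$. Let $X_1$ be the definable set of $v$ such that $V_v$ is non-empty and these coordinates are fixed on it. Their values are definable functions $f_1,\dots,f_g$ of $v\in X_1$, where possibly $g=0$.

Let $r$ be the type of $v_0$ over the parameters of the system and of $\Sigma$. For $v\models r$, no other coordinate is fixed on any non-empty clopen subset of $V_v$. By $\boxtimes_5$ there are $v_0,v_1,\dots\models r$ such that the levels of the $V_{v_n}$ lie in disjoint increasing compact subintervals of $J$.

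For $v,v'\in X_1$, write $v\prec v'$ if $p\prec q$ for some $p\in V_v$ and $q\in V_{v'}$. This is definable, since it is witnessed by at most $m$ points. Define a quasi-order on $X_1$ by
\[v\le v'\iff(\forall v''\in X_1)\,(v'\prec v''\to v\prec v'').\]
From $\boxtimes_7$ we get:
\begin{itemize}
\item[(i)] if some type in $V_v$ has smaller level than all types in $V_{v'}$, then $v\le v'$;
\item[(ii)] if all levels in $V_v$ exceed those in $V_{v_{n+1}}$, then $v\not\le v_n$, as witnessed by $v''=v_{n+1}$.
\end{itemize}
In particular the $v_{2n}$ are strictly increasing.

\step2 Join two realizations of $r$ if they are $\le$-incomparable. We claim that there is no sequence $(w_n:n<\omega)$ of non-isolated vertices, of finite diameter, on which all of $f_1,\dots,f_g$ are injective.

Let $h$ be any function satisfying the implication in Lemma \ref{lem:height}, and let $H(v)$ be its minimum on $V_v$. Suppose that $v'\not\le v$. Then there are $p\in V_v$ and $q\in\Sigma$ such that $p\prec q$, while no type of $V_{v'}$ is $\prec q$. It follows that
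\[H(v)\le h(p)<h(q)+K<H(v')+2K.\]
The condition $p\prec q$ is open in $p$ and does not involve $h$. So the values of $H$ at adjacent vertices differ by less than $2K$. Moreover, each non-isolated vertex $v$ has a non-empty clopen $O_v\subseteq V_v$, independent of $h$, on which $h<H(v)+4K$.

Given $(w_n)$ as above, choose $p_n\in O_{w_n}$ successively so as to form a separated sequence. The fixed coordinates are distinct by assumption. For each other coordinate, we can shrink $O_{w_n}$ so as to differ from the finitely many earlier types. The values of $h$ on $(p_n)$ then lie in an interval whose length does not depend on $h$. This contradicts Lemma \ref{lem:height}.

\step3 We find a definable $X_2\subseteq X_1$ containing all realizations of $r$, and a definable linear quasi-order $\preceq$ on $X_2$ which extends $\le$ and for which the $v_{2n}$ are strictly increasing.

If $g=0$, apply Step 2 to constant sequences. It shows that any two realizations of $r$ are comparable. By compactness, $\le$ is linear on some such $X_2$.

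If $g>0$, apply Lemma \ref{lem:comb} with a constant frame. By Step 2, some $f=f_l$ takes only finitely many values on the neighbours of each vertex. By compactness there are $X_2$ and $N'$ such that, for each $v\in X_2$, the function $f$ takes at most $N'$ values on the elements of $X_2$ incomparable with $v$. Put
\[S(v)=\{f(w):w\in X_2,\ w\le v\}.\]
If $v\le v'$, then $S(v)\subseteq S(v')$. If $v,v'$ are incomparable, then any $w\le v$ with $w\not\le v'$ is incomparable with $v'$, so $|S(v)\setminus S(v')|\le N'$. Thus for any $v,v'$, one of the two differences has size at most $N'$. Define
\[v\preceq v'\iff|S(v)\setminus S(v')|\le\min\bigl(N',\,|S(v')\setminus S(v)|\bigr).\]
This relation is definable and total, and it extends $\le$. It says that the relative cardinality
\[|S(v')\setminus S(v)|-|S(v)\setminus S(v')|\ \in\ \mathbb Z\cup\{\pm\infty\}\]
is non-negative. Non-negative relative cardinalities add, so $\preceq$ is transitive.

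By $\boxtimes_7$, the value of $f(w)$ determines the level of the types in $V_w$. So (ii) gives $f(v_{n+2})\notin S(v_n)$, whereas (i) gives $S(v_n)\subseteq S(v_{n+2})$. Hence the $v_{2n}$ are strictly increasing for $\preceq$.

\step4 For a point $y$, let $G(y)$ be the initial segment of $(X_2,\preceq)$ generated by those $v$ such that some type in $V_v$ omits $y$. Inclusion of the sets $G(y)$ is a definable linear quasi-order on points.

Take $i\in B$, and take $j$ strictly between the levels of $V_{v_n}$ and those of $V_{v_{n+1}}$. Then $v_n\in G(y_{i,j})$. A type omitting $y_{i,j}$ has level at most $j$, so by (i) every element of $G(y_{i,j})$ is $\preceq v_{n+1}$. Hence $G$ takes infinitely many values.
\end{proof}

\subsection{Consequences}

\begin{cor}
A complete theory interprets an infinite linear order, with parameters, if and only if one of its NIP formulas is unstable. In particular, every unstable NIP theory interprets an infinite linear order.
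\end{cor}
\begin{proof}
One direction is Theorem \ref{th:main}, after naming any parameters of the formula. Conversely, a definable linear quasi-order with infinitely many classes is unstable and has VC-dimension $1$.
\end{proof}

Rzepecki proved that a theory which interprets an infinite linear order is not hereditarily G-compact \cite[Theorem 4.9]{Rz}. So in a hereditarily G-compact theory, every NIP formula is stable.

\begin{cor}
Let $\mathcal C$ be a class of finite graphs whose neighbourhoods have bounded VC-dimension. Suppose that for every $n$, some member has vertices $a_1,\dots,a_n$, $b_1,\dots,b_n$ with $a_i$ adjacent to $b_j$ exactly when $i<j$. Then there is a first-order formula $\theta(y,y';\bar z)$ in the language of graphs with the following property. For every $n$ there are $G\in\mathcal C$ and $\bar c$ in $G$ such that $\theta(y,y';\bar c)$ defines a linear quasi-order on the vertices of $G$ with at least $n$ classes.
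\end{cor}
\begin{proof}
Apply Theorem \ref{th:main} to the edge relation of an ultraproduct of those members, and use \L o\'s's theorem.
\end{proof}

\end{document}
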